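\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\lr}[1]{\langle #1\rangle}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Asymptotic stability of line multi-solitons for the KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

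\begin{abstract}
We prove that every regular line multi-soliton of the KP-II equation on $\R^2$ is asymptotically stable, up to slow modulation, under smooth compactly supported perturbations of zero mean in $x$, and that the radiation scatters in $L^2$. Only a space-time Lebesgue norm of the free evolution of the perturbation has to be small. The proof combines a Darboux transformation with bilinear estimates carrying a small power of a controlling norm.
\end{abstract}
\maketitle

\section{Introduction}

The KP-II equation for a function $u:\R^{1+2}\to\R$ is
\begin{equation}\label{KP}
u_t+u_{xxx}-6uu_x+3\p_x^{-1}u_{yy}=0 .
\end{equation}
It describes long waves on shallow water which depend weakly on the transverse variable $y$ \cite{KP}, and it has a large family of explicit non-decaying solutions. Fix integers $1\le N<M$, real numbers $\kappa_1<\dots<\kappa_M$, and a real $N\times M$ matrix $A$ of rank $N$ whose maximal minors $\Delta_I(A)$ are non-negative. Here $I$ runs over the $N$-element subsets of $\{1,\dots,M\}$. For $\vt,k\in\R^M$ with $k_1<\dots<k_M$, write $\vt_I=\sum_{i\in I}\vt_i$, $k_I=\sum_{i\in I}k_i$ and $V_I(k)=\prod_{i<j\in I}(k_j-k_i)$, and let
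\[
\cQ_A(\vt,k)=-2\,\p_s^2\big|_{s=0}\log\sum_I\Delta_I(A)V_I(k)e^{\vt_I+sk_I}.
\]
The \emph{line multi-soliton} with parameters $(\kappa,A)$ is the solution
\[
Q=\cQ_A(\theta,\kappa),\qquad \theta_j=\kappa_jx+\kappa_j^2y-4\kappa_j^3t .
\]
It is concentrated along a moving network of segments and half-lines, see \cite{CK,KW}. The case $N=1$, $M=2$ is the line soliton. Our purpose is to determine the long time behaviour of localised perturbations of $Q$ for every choice of $(\kappa,A)$.

The line soliton has been studied in depth. Mizumachi and Tzvetkov \cite{MT} proved its stability for perturbations periodic in $y$, using the Miura map as Merle and Vega \cite{MV} had done for KdV. On the plane, Mizumachi \cite{M1,M2,M3} proved modulational stability in $L^2$ and local asymptotic stability, and showed that a perturbation may leave a permanent phase shift. Pompili \cite{Po} recovered stability by a B\"acklund transform on a set of codimension one, and constructed this transform for a subclass of multi-solitons. For multi-solitons, Wu \cite{Wu} obtained a uniform $L^\infty$ bound for small perturbations by inverse scattering, and Mizumachi \cite{M4} proved the linear stability of elastic $2$-line solitons. Their modulational $L^2$ stability and their asymptotic stability are recorded as open in \cite{Po}, and we know of no later solution. For decaying solutions of \eqref{KP} we refer to \cite{Bo,HHK,Chen}.

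Let $S(t)$ be the free evolution, with symbol $e^{it\omega}$ where $\omega=\xi^3-3\eta^2/\xi$, and let $H^{m,0}=L^2_yH^m_x$. Given phases $\vt=(\vt_1,\dots,\vt_M)$ depending on $(t,x,y)$, we write
\[
\gamma_{ij}=(\vt_i-\theta_i)-(\vt_j-\theta_j).
\]
Note that $\cQ_A$ does not change if the same number is added to all phases. Admissible solutions are defined in Section \ref{sec:global}. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $Q$ be a line multi-soliton and $m=2N+6$. For all $R,B,\alpha>0$ there are $\epsilon,C>0$ with the following property. Suppose that $g\in C_0^\infty((-R,R)^2)$ is real, that $\int g\,dx=0$ for all $y$, and that
\begin{equation}\label{hyp}
\|g\|_{H^{m,0}}\le B,\qquad \|S(t)g\|_{L^4(\R^{1+2})}\le\epsilon .
\end{equation}
Then \eqref{KP} has a unique global admissible solution with $u(0)=Q(0)+g$. There is a matrix $A'$ with non-negative maximal minors, which has the same vanishing maximal minors as $A$ and satisfies $|A'-A|\le\alpha$, and there are $C^1$ phases $\vt$ with $|\gamma_{ij}(0,0,0)|\le\alpha$, such that $Q_\vt:=\cQ_{A'}(\vt,\p_x\vt)$ has the following properties.
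\begin{enumerate}
\item For all $t\in\R$ and all $i,j$,
\[
\|u(t)-Q_\vt(t)\|_{L^2}\le C\|g\|_{H^{m,0}},\qquad
\|\p_x\vt_j(t)-\kappa_j\|_{L^\infty}+\|\p_y\gamma_{ij}(t)\|_{L^\infty}\le\alpha .
\]
\item As $t\to\pm\infty$,
\[
\|u(t)-Q_\vt(t)\|_{L^\infty}+\|\p_x\vt_j(t)-\kappa_j\|_{L^\infty}+\|\nabla_{t,x,y}\gamma_{ij}(t)\|_{L^\infty}\to0 .
\]
\item There are $u_\pm\in L^2(\R^2)$ with $\|u(t)-Q_\vt(t)-S(t)u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

No genericity of $(\kappa,A)$ is assumed. To our knowledge, part (iii) is new even for a single line soliton. Modulation cannot be avoided, as is known for the line soliton \cite{M1,M3}. We do not obtain a rate of decay or a bound for the phase shifts $\gamma_{ij}$ themselves.

By the Strichartz estimate $\|S(t)g\|_{L^4}\ls\|g\|_{L^2}$, the theorem covers all small perturbations of the stated type.

\begin{corollary}\label{cor}
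Let $R>0$, and let $g\in C_0^\infty((-R,R)^2)$ be real, of zero mean in $x$, and sufficiently small in $H^{m,0}$. Then the conclusions of Theorem \ref{thm:main} hold, and for every $r>0$
\[
\lim_{t\to\pm\infty}\ \sup_{z\in\R^2}\ \inf_{s\in\R^M}\|u(t)-\cQ_{A'}(\theta(t)+s,\kappa)\|_{L^\infty(B_r(z))}=0 .
\]
\end{corollary}

The theorem also covers perturbations of arbitrarily large $L^2$ norm, such as $g=\cos(\ell y)g_0$ with $g_0$ fixed and $\ell$ large. Indeed, if $\widehat f\in C_0^\infty(\{\xi\ne0\})$, then van der Corput's lemma in $\xi$ and the dispersive estimate \cite{Sa} give $|S(t)(e^{i\ell y}f)|\ls\min\{1,(\ell^2|t|)^{-1/2},|t|^{-1}\}$. Hence $\|S(t)(e^{i\ell y}f)\|_{L^4}\to0$, and this extends to all $f\in L^2$ by density.

As in \cite{MV,MT,Po}, we remove the solitons, evolve the remaining background $q$, and put the solitons back. There are two obstacles. First, the Darboux transformation leaves tails of size $|y|^{-1}$ along the rays $x+2\kappa_jy=0$, $y<0$. In general these just fail to lie in the critical space $\dot H^{-1/2,0}$, so the scattering theory of Hadac, Herr and Koch \cite{HHK} does not apply to $q$. Second, the matrix $A$ changes, and we must show that none of its vanishing minors becomes negative. This is done in Section \ref{sec:darboux} by a triangular factorisation.

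To overcome the first obstacle we use the main idea of Candy and Herr \cite{CH}. For the Dirac-Klein-Gordon system, they refined the multilinear estimates in $V^2$ spaces so that a small power of an $L^4$ controlling norm appears on the right, and thereby controlled large solutions. Theorem \ref{thm:bil} is an estimate of this kind for \eqref{KP}. Our controlling norm is a supremum over frequency intervals, with a small weight that penalises concentration. The small power allows large perturbations. The weight produces an off-diagonal gain, which replaces the $\ell^2$ summation in \cite{HHK} and allows the tails.

In Section \ref{sec:not} we define the function spaces. Section \ref{sec:global} contains the global theory for the background, based on Theorem \ref{thm:bil}. In Section \ref{sec:jost} we construct the Jost solutions, and in Section \ref{sec:darboux} we remove the solitons. Theorem \ref{thm:main} and Corollary \ref{cor} are proved in Section \ref{sec:proof}. Sections \ref{sec:prelim} and \ref{sec:multi} contain the proof of Theorem \ref{thm:bil}.

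\section{Notation and Function Spaces}\label{sec:not}

The variables dual to $(x,y)$ are $(\xi,\eta)$, and $H^\infty=\bigcap_sH^s(\R^2)$. For an interval $\iota\subset\R$ of length $|\iota|$, let $P_\iota$ be the projection to $\xi\in\iota$. These projections are uniformly bounded on $L^4$. The letters $\lambda,\nu$ denote elements of $2^{\mathbb Z}$, and $u_\lambda$ is the projection of $u$ to $\lambda\le|\xi|<2\lambda$. A \emph{free wave} is a function $Sf=S(t)f$. Norms of space-time functions are taken over $\R^{1+2}$.

For right continuous $u:\R\to L^2$, let
\[
\|u\|_{V^2}^2=\sup_t\|u(t)\|_{L^2}^2+\sup_{t_0<\dots<t_J}\sum_{i=1}^J\|S(-t_i)u(t_i)-S(-t_{i-1})u(t_{i-1})\|_{L^2}^2 ,
\]
see \cite{KT,HHK}. If this norm is finite, then $S(-t)u(t)$ has limits as $t\to\pm\infty$. Let $C_{<d}$ be a smooth space-time Fourier cutoff to $|\tau-\omega|\le d$ which equals one for $|\tau-\omega|\le d/2$, and let $C_{\ge d}=1-C_{<d}$. By \cite[Corollaries 2.18 and 2.21]{HHK},
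\begin{equation}\label{V2}
\|u\|_{L^4}+d^{1/2}\|C_{\ge d}u\|_{L^2}+\|C_{<d}u\|_{V^2}\ls\|u\|_{V^2}.
\end{equation}
We use the following variant of the square-summed spaces in \cite{HTT}:
\[
\|u\|_{\cV}^2=\sup\sum_i\|P_{\iota_i}u\|_{V^2}^2,
\]
where the supremum is over finite families of disjoint intervals. Then $\|u\|_{V^2}\le\|u\|_\cV$, $\|Sf\|_\cV=\|f\|_{L^2}$, the operators $C_{<d}$ are uniformly bounded on $\cV$, and
\begin{equation}\label{sq}
\sum_i\|P_{\iota_i}u\|_\cV^2\le\|u\|_\cV^2\qquad\text{for disjoint intervals }\iota_i .
\end{equation}

\begin{lemma}\label{lem:dual}
If $F\in L^1_{\rm loc}(\R,L^2)$, then $\|\int_0^tS(t-s)F(s)ds\|_\cV\ls\sup|\int F\overline\varphi\,dt\,dx\,dy|$, where $\varphi$ has bounded support in time and $\|\varphi\|_\cV\le1$.
\end{lemma}
\begin{proof}
Fix disjoint intervals $\iota_l$. By $\ell^2$ duality it is enough to test $F$ against finite sums
\[
\varphi=\sum_{l,i}\mathbf 1_{J_{l,i}}(t)S(t)P_{\iota_l}\phi_{l,i},\qquad\sum_{l,i}\|\phi_{l,i}\|_{L^2}^2\le1,
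\]
where for each $l$ the $J_{l,i}$ are disjoint, bounded, half-open intervals. For any interval $\iota$, orthogonality in $l$ gives $\|P_\iota\varphi\|_{V^2}^2\ls\sum_{l,i}\|P_\iota\phi_{l,i}\|_{L^2}^2$. Thus $\|\varphi\|_\cV\ls1$.
\end{proof}

Fix $\delta=\frac1{50}$. For $n\ge0$ we define the solution norm and the controlling norm by
\[
\|u\|_{Z^n}=\sup_{\lambda,\iota}\frac{\lr\lambda^n\|P_\iota u\|_\cV}{\lambda^{1/2}(|\iota|/\lambda)^\delta},\qquad
\|u\|_{D^n}=\sup_{\lambda,\iota}\frac{\lr\lambda^n\|P_\iota u\|_{L^4}}{\lambda^{1/2}(|\iota|/\lambda)^\delta},
\]
where $\iota$ runs over the intervals in $\{\lambda\le|\xi|<2\lambda\}$. For $n=0$ both are scaling invariant. Data are measured in
\[
\|f\|_{X^n}=\sup_\xi\lr\xi^n\|\widehat f(\xi,\cdot)\|_{L^2_\eta}.
\]
We have $\|u\|_{D^n}\ls\|u\|_{Z^n}$ and $\|Sf\|_{Z^n}\ls\|f\|_{X^n}$. For $n\ge1$, summation over $\lambda$ gives $\|\lr{\p_x}^{n-1}u\|_{V^2}\ls\|u\|_{Z^n}$, and we let $Z^n$ be the corresponding Banach space of continuous $L^2$ valued functions.

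\section{Global theory for the background}\label{sec:global}

\begin{definition}
A pair $(u,w)$ of real functions is a \emph{classical solution} of \eqref{KP} if $u$, $u_t$, $w$ and all their spatial derivatives are continuous, and
\[
u_t+u_{xxx}-6uu_x+3w_y=0,\qquad w_x=u_y .
\]
It is \emph{admissible} if, for some $K\ge1$, the functions $u$, $w$ and each of their spatial derivatives are bounded in $L^\infty(\R^2)\cap L^2(\{|x|\ge K|y|\})$, locally uniformly in $t$.
\end{definition}

Multi-solitons are admissible. So is every classical solution which differs from one by a pair in $C(\R,H^\infty)^2$.

\begin{lemma}\label{lem:uniq}
If $(u,w)$ and $(u',w')$ are admissible and $u(0)=u'(0)$, then $u=u'$.
\end{lemma}
\begin{proof}
By the symmetry $(t,x)\mapsto(-t,-x)$ we may assume $t\ge0$. Put $U=u-u'$, $W=w-w'$ and $\phi=(1+e^{2K\lr y-x})^{-1}$. This weight is integrable outside $\{x\ge K|y|\}$, and it satisfies $|\phi_y|\le2K\phi_x$ and $\phi_x+|\phi_{xxx}|\ls\phi$. Integration by parts gives
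\[
\frac d{dt}\int U^2\phi+3\int(U_x^2+W^2)\phi_x=6\int UW\phi_y+\int U^2\big(\phi_{xxx}+3(u+u')_x\phi-3(u+u')\phi_x\big).
\]
The right hand side is at most $3\int W^2\phi_x+C\int U^2\phi$, and Gronwall's inequality applies.
\end{proof}

Let $\cI(u,v)=\int_0^tS(t-s)\p_x(uv)(s)\,ds$. The following estimate is proved in Section \ref{sec:multi}.

\begin{theorem}\label{thm:bil}
Let $n\ge1$. Put $\|u\|_{n,*}=\|u\|_{D^n}^\delta\|u\|_{Z^n}^{1-\delta}$ if $u$ is a free wave, and $\|u\|_{n,*}=\|u\|_{Z^n}$ otherwise. Then, for all $u,v\in Z^n$,
\[
\|\cI(u,v)\|_{Z^n}\ls\|u\|_{n,*}\|v\|_{n,*}.
\]
\end{theorem}

\begin{theorem}\label{thm:bg}
Let $n\ge1$. There is $c_0>0$ such that the following holds. Let $q_0$ be real, with $q_0$ and all its derivatives in $X^n$, and $\p_yq_0=\p_xw_0$ for some real $w_0\in H^\infty$. If
\[
\varrho:=\|Sq_0\|_{D^n}^\delta\|q_0\|_{X^n}^{1-\delta}\le c_0,
\]
then there is a classical solution $(q,w_q)\in C(\R,H^\infty)^2$ with $q(0)=q_0$ and $\|q-Sq_0\|_{Z^n}\ls\varrho^2$. For every $s$, the function $q$ is bounded in $H^s$, and $S(-t)q(t)$ converges in $H^s$ to limits $q_\pm$ as $t\to\pm\infty$.
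\end{theorem}
\begin{proof}
We solve $r=3\cI(Sq_0+r,Sq_0+r)$. By Theorem \ref{thm:bil}, the right hand side maps a ball of radius $C\varrho^2$ in $Z^n$ to itself, with Lipschitz constant $O(\varrho)$. Let $q=Sq_0+r$, where $r$ is the fixed point.

The equation for $r$ is polynomial in $(q_0,r)\in X^n\times Z^n$, and its linearisation in $r$ is invertible. The translates of $q_0$ form a smooth family in $X^n$, so by the implicit function theorem the translates of $q$ form a smooth family in $Z^n$. Hence all spatial derivatives of $q$ lie in $Z^n\subset V^2$, which gives the bounds and the limits. Finally, take $w_q=S(t)w_0+3\int_0^tS(t-s)\p_y(q^2)\,ds$.
\end{proof}

\section{Jost solutions}\label{sec:jost}

Write $L_u=\p_y-\p_x^2+u$. The Lax pair of a classical solution $(u,w)$ is
\begin{equation}\label{lax}
L_u\psi=0,\qquad \psi_t=-4\psi_{xxx}+6u\psi_x+3(u_x+w)\psi .
\end{equation}
As in \cite{Po}, we construct positive solutions through the forced Burgers equation for $\p_x\log\psi$. For $k\in\R$, let $\cG_k=\p_x(\p_y-\p_x^2-2k\p_x)^{-1}$, with the inverse taken forward in $y$. Its kernel is supported in $y>0$ and bounded by $C(|x+2ky|+y^{1/2})^{-2}$, so it lies in $L^{3/2,\infty}\cap(L^1+L^2)$. The operator $\p_x\cG_k$ is bounded on $L^2$. By the convolution inequality in Lorentz spaces \cite{ON},
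\begin{equation}\label{hls}
\cG_k:L^{3/2,\infty}\to L^{3,\infty},\qquad \cG_k:L^2\to L^6,\qquad
\|\cG_k(v\sigma)\|_{L^6}\ls\|v\|_{L^{3,\infty}}\|\sigma\|_{L^6}.
\end{equation}
Let $\|v\|_\cX=\sum_{l=0}^N\|\p_x^lv\|_{L^{3,\infty}\cap L^\infty(\R^2)}$. Since $L^{3/2,\infty}\cap L^\infty\subset L^2$, we also have
\begin{equation}\label{alg}
\|\cG_k(vv')\|_\cX\ls\|v\|_\cX\|v'\|_\cX .
\end{equation}

\begin{lemma}\label{lem:G}
We have $\|\cG_kf\|_\cX\ls\sup_\lambda\lambda^{-1/2}\lr\lambda^{N+2}\|f_\lambda\|_{L^2}$.
\end{lemma}
\begin{proof}
The symbol of $\cG_k$ is $i\xi/(\xi^2+i(\eta-2k\xi))$. By Plancherel and Cauchy-Schwarz,
\begin{equation}\label{Gl}
\|\cG_kf_\lambda\|_{L^2}\ls\lambda^{-1}\|f_\lambda\|_{L^2},\qquad\|\cG_kf_\lambda\|_{L^\infty}\ls\lambda^{1/2}\|f_\lambda\|_{L^2}.
\end{equation}
Suppose the supremum equals one and $l\le N$. Then $\p_x^l\cG_kf_\lambda$ is $O(\lambda^{-1/2})$ in $L^2$ and $O(\lambda\lr\lambda^{-2})$ in $L^\infty$. This gives the $L^\infty$ bound. For $s>0$ and small $c$, the frequencies $\lambda\le cs$ contribute at most $s/2$ pointwise, and the others contribute $O(s^{-1/2})$ in $L^2$. Thus $|\{|\p_x^l\cG_kf|>s\}|\ls s^{-3}$.
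\end{proof}

\begin{proposition}\label{prop:jost}
Let $(q,w_q)$ be as in Theorem \ref{thm:bg}, and suppose that $\sup_t\|\cG_kq(t)\|_\cX$ is sufficiently small. Then the Lax pair of $(q,w_q)$ has a global solution $\psi=e^\vt$ such that $v=\p_x\vt-k$ satisfies
\begin{equation}\label{burg}
v=\cG_k(v^2-q),\qquad\|v(t)\|_\cX\le2\|\cG_kq(t)\|_\cX,\qquad
\sum_{l=1}^N\|\p_x^lv(t)\|_{L^2}\ls\|q(t)\|_{H^{N-1,0}}+\|v(t)\|_\cX^2 .
\end{equation}
Moreover, $\nabla_{x,y}v$ is bounded in every $H^s$, and $v(t)$ and all its spatial derivatives tend to zero in $L^4\cap L^\infty$ as $t\to\pm\infty$.
\end{proposition}
\begin{proof}
For each $t$, the contraction principle and \eqref{alg} give a solution of $v=\cG_k(v^2-q)$ obeying the second bound in \eqref{burg}. The third follows from the $L^2$ bound for $\p_x\cG_k$. Iterating this, with $\|\p_x^l(v^2)\|_{L^2}\ls\|v\|_{L^\infty}\|\p_x^lv\|_{L^2}$ for $l\ge1$, we bound all $x$-derivatives of $v$ in $L^2$. The equation $v_y=v_{xx}+2kv_x+(v^2-q)_x$ then bounds all other derivatives.

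By \eqref{hls} and smallness,
\[
\|v(t)\|_{L^6}\le2\|\cG_kq(t)\|_{L^6},\qquad\|v(t)-v(t')\|_{L^6}\ls\|q(t)-q(t')\|_{L^2}.
\]
Approximate $q_\pm$ in $L^2$ by functions with Fourier transform in $C_0^\infty(\{\xi\neq0\})$, whose free evolutions decay by stationary phase. This shows that $\|v(t)\|_{L^6}\to0$, and the claimed decay follows by interpolation.

It remains to construct $\vt$. Put $p=k+v$ and
\[
\mathcal C=p_x+p^2-q,\qquad\mathcal B=-4(p_{xx}+3pp_x+p^3)+6qp+3q_x+3w_q .
\]
Then $e^\vt$ solves \eqref{lax} exactly when $d\vt=p\,dx+\mathcal C\,dy+\mathcal B\,dt$. We know that $p_y=\mathcal C_x$. Given this, the equation for $q$ is equivalent to $q_t=\mathcal B_{xx}+2p\mathcal B_x-\mathcal B_y$, which is the compatibility condition of \eqref{lax}. Let $\sigma=p_t-\mathcal B_x$. Since $v$ is locally Lipschitz in $t$ with values in $L^6$, we have $\sigma\in L^\infty_{\rm loc}(\R,L^6)$, and
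\[
\mathcal C_t-\mathcal B_y=\sigma_x+2p\sigma,\qquad\sigma_y=(\sigma_x+2p\sigma)_x .
\]
A solution of $(\p_y-\p_x^2-2k\p_x)F=0$ in $L^6(\R^2)$ has Fourier support at the origin and therefore vanishes. Hence $\sigma=2\cG_k(v\sigma)$ for almost every $t$, and $\sigma=0$ by \eqref{hls}. So the one-form above is closed, and we take $\vt$ to be a primitive.
\end{proof}

\section{Removing the solitons}\label{sec:darboux}

Wronskians are taken in $x$, and $*$ denotes the formal adjoint. Below, $f$ is a column vector and $\chi$ is a row vector.

\begin{lemma}\label{lem:darboux}
Let $f=(f_1,\dots,f_N)$ satisfy $L_uf=0$ and $W=\Wr(f)\ne0$. Put $D\phi=\Wr(f,\phi)/W$ and $u'=u-2\p_x^2\log|W|$.
\begin{enumerate}
\item We have $L_{u'}D=DL_u$. If $(u,w)$ is a classical solution and $f$ solves \eqref{lax}, then the pair $(u',w-2\p_x\p_y\log|W|)$ is a classical solution.
\item Define $\chi$ by $\chi\,\p_x^pf=\delta_{p,N-1}$ for $0\le p<N$. Then $(\p_x^p\chi)f=(-1)^{N-1}\delta_{p,N-1}$ for $0\le p<N$, and
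\[
\Wr(\chi)W=\pm1,\qquad D^*\chi=0,\qquad L_{u'}^*\chi=0 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the classical Darboux covariance of \eqref{lax}, see \cite{MS}. Apart from the last identity, (ii) is the usual duality between a linear ODE and its adjoint. For the last identity, let $a_p=\chi\,\p_x^pf$, so that $a_N=W_x/W$. For $p<N$, differentiating $a_p$ in $y$ and in $x$ gives
\[
\chi_y\,\p_x^pf=u\delta_{p,N-1}-a_{p+2},\qquad\chi_{xx}\,\p_x^pf=a_{p+2}-2\p_xa_{p+1}.
\]
Thus $(\chi_y+\chi_{xx})\p_x^pf=u'\delta_{p,N-1}$ for all $p<N$, that is, $\chi_y+\chi_{xx}=u'\chi$.
\end{proof}

In this section and the next, $g$ is as in Theorem \ref{thm:main} and $n=N+2$. Implicit constants may depend on $\kappa,A,R,B$, and $o(1)$ denotes a quantity which tends to zero with $\epsilon$, uniformly in $g$. In this section $t=0$. We write $e_j=e^{\theta_j}$, $\be=(e_1,\dots,e_M)$ as a column, and $\Omega=\{y<-R\}$.

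\begin{proposition}\label{prop:remove}
Let $\epsilon$ be small. There are a number $\beta=o(1)$ with $\beta\ls\|g\|_{H^{m,0}}$, a smooth real function $q_0$, and an exponentially bounded vector $f'$ with $L_{q_0}f'=0$ and $\Wr(f')\neq0$, such that the following holds.
\begin{enumerate}
\item $q_0-2\p_x^2\log|\Wr(f')|=Q(0)+g$.
\item $\|q_0-g\|_{X^n}+\|q_0\|_{L^{3/2,\infty}(\Omega)}\ls\beta$. All derivatives of $q_0$ lie in $X^n$, and $\p_yq_0=\p_xw_0$ with $w_0\in H^\infty$.
\item On $\Omega$ we have $f'=A'\psi'$, where $L_{q_0}\psi'_j=0$ and $|\psi_j'/e_j-1|\ls\beta$ for $j=1,\dots,M$.
\item $|A'-A|\ls\beta$, and the maximal minors of $A'$ are non-negative and vanish exactly when those of $A$ do.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: The adjoint solutions.} Apply Lemma \ref{lem:darboux} with $u=0$ and $f=A\be$. By the Cauchy-Binet formula $u'=Q$. We obtain $D$ and $\chi$ with $L_0^*D^*=D^*L_Q^*$, $D^*\chi=0$ and $L_Q^*\chi=0$.

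Let $\chi'$ solve the backward heat equation $L_{Q+g}^*\chi'=0$ with $\chi'=\chi$ for $y\ge R$. More precisely, $\chi'-\chi$ is the decaying solution of $L_{Q+g}^*(\chi'-\chi)=-g\chi$. By energy estimates with weights $e^{ax}$, $a\in\R$, this difference and its derivatives decay faster than any exponential in $x$, locally uniformly in $y$. On $|y|\le R$ it is bounded in $L^\infty_yH^m_x\cap H^1_yH^{m-2}_x$ by a constant depending on $B$. The row vector $\zeta=-D^*\chi'$ vanishes for $y\ge R$ and satisfies
\[
L_0^*\zeta=F:=D^*(g\chi'),\qquad\operatorname{supp}F\subset(-R,R)^2,\qquad\|F\|_{H^{m-N,0}}\ls\|g\|_{H^{m,0}} .
\]
Define
\[
\beta=\max_j\sup_{|y|\le R}\|(e_j\zeta)(\cdot,y)\|_{W^{n+3,1}(\R)} .
\]
Since $m-N=n+4$, weighted energy estimates and the Arzel\`a-Ascoli theorem show that $F\mapsto e_j\zeta$ is a compact map into $C([-R,R],W^{n+3,1})$. In particular $\beta\ls\|g\|_{H^{m,0}}$.

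Now take a sequence of perturbations with $\epsilon\to0$. It converges weakly to zero in $L^2$, since every weak limit has a free evolution of $L^4$ norm zero. The corresponding $\chi'$ are precompact in $C([-R,R]^2)$. Hence $F\rightharpoonup0$ and $\beta\to0$. This proves $\beta=o(1)$.

\textbf{Step 2: Proof of (i) and (ii).} Define the $M\times N$ matrix $\Gamma=\int_{-\infty}^x\be\,\zeta\,dx'$, with rows $\Gamma_j$. On $\Omega$ we have $\zeta_y=-\zeta_{xx}$, and therefore
\begin{equation}\label{Gamma}
\Gamma_y=\be_x\zeta-\be\,\zeta_x,\qquad\p_y\Gamma_j=-\p_x^2\Gamma_j+2\kappa_j\p_x\Gamma_j .
\end{equation}
Thus $e_j\zeta=\p_x\Gamma_j$ solves a backward heat equation with constant drift on $\Omega$. For all $y$, all $1\le p\le\infty$ and $1\le l\le n+3$, it follows that
\begin{equation}\label{heat}
|\Gamma|\ls\beta,\qquad\|\p_x^l\Gamma(\cdot,y)\|_{L^p}\ls\beta\lr y^{-(l-1/p)/2}.
\end{equation}

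Define the $N\times N$ matrix $E$ by $\p_x^p\chi'=(\p_x^p\chi)E$ for $0\le p<N$. Differentiating these relations and using Lemma \ref{lem:darboux}(ii) gives $E_x=f\zeta$. Also $E\to1$ as $x\to\pm\infty$, because the inverse Wronskian matrix of $\chi$ grows at most exponentially. With $c=\int_\R\be\,\zeta\,dx$, which is independent of $y$ on $\Omega$, we conclude that
\begin{equation}\label{Ac}
E=1+A\Gamma,\qquad Ac=0,\qquad|c|\ls\beta .
\end{equation}
In particular $h=\log\det E$ is well defined, and $\Wr(\chi')=e^h\Wr(\chi)\ne0$.

We apply Lemma \ref{lem:darboux}(ii) to $\chi'$, with the direction of $y$ reversed. Up to sign, the dual vector is $f'=E^{-1}f$. Hence $L_{q_0}f'=0$, where
\[
q_0=Q+g-2\p_x^2\log|\Wr(\chi')|=g-2h_{xx}.
\]
Since $\Wr(f')\Wr(\chi')=\pm1$, this proves (i).

By the chain rule, $\p_x^lh$ obeys the second bound in \eqref{heat}. For $0\le i\le n$, the Fourier transform in $x$ of $\p_x^{i+2}h$ is therefore bounded by
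\[
\min\{|\xi|\,\|\p_x^{i+1}h\|_{L^1_x},\ |\xi|^{-1}\|\p_x^{i+3}h\|_{L^1_x}\}\ls\beta\min\{|\xi|,\ |\xi|^{-1}\lr y^{-1}\}.
\]
The right hand side is $O(\beta)$ in $L^2_y$, uniformly in $\xi$. So $\|h_{xx}\|_{X^n}\ls\beta$. The bounds $\|h_{xx}\|_{L^\infty_x}\ls\beta\lr y^{-1}$ and $\|h_{xx}\|_{L^1_x}\ls\beta\lr y^{-1/2}$ give $|\{|h_{xx}|>s\}|\ls(\beta/s)^{3/2}$.

By \eqref{Gamma}, and by smoothness on $|y|\le R$, we have $\|\p^ah(\cdot,y)\|_{L^p}\le C_{a,g}\lr y^{-(|a|-1/p)/2}$ for every multi-index $a$ which contains an $x$-derivative. The remaining claims in (ii) follow, with $w_0=\p_y\int_{-\infty}^xg-2h_{xy}$.

\textbf{Step 3: Proof of (iii).} On $\Omega$, let $\Lambda=1+\Gamma A$ and $\Psi=\Lambda^{-1}\be$. Then $\det\Lambda=e^h$ and $A\Psi=f'$. By \eqref{Gamma}, $\Lambda_x=\be\,\zeta A$ and $\Lambda_y-\Lambda_{xx}=-2\be\,\zeta_xA$. Applying $L_0$ to $\Lambda\Psi=\be$ gives
\[
\Psi_y-\Psi_{xx}=2(\zeta A\Psi)_x\Psi,\qquad\zeta A\Psi=\operatorname{tr}(\Lambda^{-1}\Lambda_x)=h_x .
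\]
Hence $L_{q_0}\Psi=0$ on $\Omega$. Factorise
\[
1+cA=T_-^{-1}T_+,\qquad T_\pm=1+O(\beta),
\]
with $T_+$ upper triangular and $T_-$ lower triangular. Put $\psi'=T_+\Psi$ and $A'=AT_+^{-1}$, so that $f'=A'\psi'$. From $\Psi=\be-\Gamma f'$ we obtain the two formulas
\begin{equation}\label{two}
\psi'=T_+(\be-\Gamma f')=T_-\big(\be+(c-\Gamma)f'\big).
\end{equation}

Fix $j$, and suppose first that $x+2\kappa_jy\le0$. As $y<0$, the identity
\[
\theta_l-\theta_j=(\kappa_l-\kappa_j)(x+2\kappa_jy)+(\kappa_l-\kappa_j)^2y
\]
shows that $e_l\le e_j$ for $l\ge j$. We claim that $|\Gamma_l|e_i\ls\beta e_j$ for all $l\ge j$ and all $i$. If $i>l$, this follows from $|\Gamma_l|\ls\beta$. If $i\le l$, then $e_l/e_i$ is non-decreasing in $x$, so
\[
|\Gamma_l|\le\frac{e_l}{e_i}\int_\R e_i|\zeta|\,dx\ls\beta\frac{e_l}{e_i}\le\beta\frac{e_j}{e_i}.
\]
Since $|f'|\ls\sum_ie_i$, the first formula in \eqref{two} gives $|\psi_j'-e_j|\ls\beta e_j$. If $x+2\kappa_jy\ge0$, we argue in the same way with the second formula, the indices $l\le j$, and $c-\Gamma=\int_x^\infty\be\,\zeta$.

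\textbf{Step 4: Proof of (iv).} Clearly $|A'-A|\ls\beta$, so positive minors stay positive. Let $A_J$ be the submatrix of $A$ formed by the columns in $J$. A \emph{cyclic interval} is an interval in $\{1,\dots,M\}$ or the complement of one. We use the following description of positroids \cite{Oh,ARW}: if all maximal minors of $A$ are non-negative and $\Delta_I(A)=0$, then $|I\cap J|>\rank A_J$ for some cyclic interval $J$. Thus $\Delta_I(A')=0$ follows once we show that $\rank A'_J\le\rank A_J$ for all cyclic intervals.

Let $J=[i,j]$, and let $z\in\ker A$ be supported in $J$. Then $T_+z=T_-(1+cA)z=T_-z$. By triangularity, this vector is supported in $[1,j]\cap[i,M]=J$, and it lies in $\ker A'$. Hence $\rank A'_J\le\rank A_J$.

Now let $J$ be the complement of $[i,j]$, and let $a$ be a row vector such that $aA$ is supported in $[i,j]$. Since $Ac=0$, we have $A'=AT_+^{-1}=AT_-^{-1}$. So $aA'$ is supported in $[i,M]\cap[1,j]$. Thus $aA_J=0$ implies $aA'_J=0$, and again $\rank A'_J\le\rank A_J$.
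\end{proof}

Step 4 was suggested by the description of the symplectic leaves of the standard Poisson structure on Grassmannians \cite{GY}, although that theory is not used.

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
Uniqueness is Lemma \ref{lem:uniq}. Let $q_0,f',A',\psi',\beta$ be given by Proposition \ref{prop:remove}.

\textbf{Step 1: The background.} Since $g$ has compact support and zero mean in $x$,
\begin{equation}\label{ghat}
\|\widehat g(\xi,\cdot)\|_{L^2}\ls\|g\|_{H^{m,0}}\min\{|\xi|,|\xi|^{-m}\}.
\end{equation}
The quotient in the definition of $\|Sg\|_{D^n}$ is therefore $O\big((|\iota|/\lambda)^{1/2-\delta}\min\{\lambda,\lambda^{n-m}\}\big)$. This is small outside a compact range of $(\lambda,|\iota|/\lambda)$, and inside such a range the quotient is $O(\epsilon)$ by \eqref{hyp}. Hence $\|Sg\|_{D^n}=o(1)$. By Proposition \ref{prop:remove}(ii),
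\[
\|q_0\|_{X^n}\ls\|g\|_{H^{m,0}},\qquad\|Sq_0\|_{D^n}=o(1).
\]
Theorem \ref{thm:bg} now gives a global solution $(q,w_q)$ with
\begin{equation}\label{qbound}
\|q\|_{Z^n}\ls\|g\|_{H^{m,0}},\qquad\|q-Sg\|_{Z^n}=o(1).
\end{equation}

\textbf{Step 2: The phases.} Let $k=\kappa_j$. We claim that $\sup_t\|\cG_kS(t)g\|_\cX=o(1)$. By \eqref{Gl} and \eqref{ghat}, the functions $\p_x^l\cG_kS(t)g_\lambda$ with $l\le N$ have $L^2\cap L^\infty$ norms bounded by a fixed summable sequence. By interpolation, it is enough to show that for each fixed $\lambda$ they are $o(1)$ in $L^\infty_{t,x,y}$. By Cauchy-Schwarz, the frequencies $|\eta|\ge K$ contribute $O_\lambda(K^{-1/2})$ for large $K$. The remaining part has compact space-time Fourier support, so it is $O_{\lambda,K}(\epsilon)$ by Bernstein's inequality and \eqref{hyp}. This proves the claim.

By \eqref{qbound} and Lemma \ref{lem:G}, $\sup_t\|\cG_kq(t)\|_\cX$ is both $o(1)$ and $O(\|g\|_{H^{m,0}})$. Proposition \ref{prop:jost} gives solutions $\psi_j=e^{\vt_j}$ of the Lax pair of $q$, and the functions $v_j=\p_x\vt_j-\kappa_j$ satisfy
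\begin{equation}\label{vbound}
\sup_t\|v_j(t)\|_\cX=o(1),\qquad\sup_t\sum_{l=1}^N\|\p_x^lv_j(t)\|_{L^2}\ls\|g\|_{H^{m,0}} .
\end{equation}
In the formulas $\p_y\vt_j=\mathcal C$ and $\p_t\vt_j=\mathcal B$, the terms $-q$ and $3w_q$ do not depend on $j$. Therefore $\|\p_y\gamma_{ij}\|_{L^\infty}=o(1)$. Since $q$ scatters in every $H^s$, it tends to zero in $L^\infty$, and so
\begin{equation}\label{gam}
\|v_j(t)\|_{L^\infty}+\|\nabla_{t,x,y}\gamma_{ij}(t)\|_{L^\infty}\to0\qquad\text{as }t\to\pm\infty .
\end{equation}

\textbf{Step 3: The initial data.} At $t=0$ and on $\Omega$, the function $\mu=\psi_j'/e_j$ takes values in $[\frac12,2]$ and solves $\mu_y-\mu_{xx}-2k\mu_x=-q_0\mu$. Write Duhamel's formula from a level $y'$, differentiate in $x$, and let $y'\to-\infty$. The homogeneous term is $O(|y-y'|^{-1/2})$, so $\mu_x=-\cG_k(q_0\mu)$ on $\Omega$. By \eqref{hls}, the bounded function $v'=\mu_x/\mu$ is $O(\beta)$ in $L^{3,\infty}(\Omega)$.

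The same argument applied to $\log\mu$ gives $v'=\cG_k(v'^2-q_0)$ on $\Omega$. Hence $v'-v_j=\cG_k((v'+v_j)(v'-v_j))$ there. As $\cG_k$ acts forward in $y$, smallness in $L^{3,\infty}$ implies $v'=v_j(0)$ on $\Omega$. Both $\psi_j'$ and $\psi_j(0)$ are annihilated by $L_{q_0}$, so they are proportional on $\Omega$. We add a constant to $\vt_j$ to make them equal. Integrating $\p_y\gamma_{ij}$ from $y=-R$ then gives $\gamma_{ij}(0,0,0)=o(1)$.

The vector $f'-A'\psi(0)$ is exponentially bounded, is annihilated by $L_{q_0}$, and vanishes on $\Omega$. By forward uniqueness for the heat equation with a bounded potential,
\begin{equation}\label{ident}
f'=A'\psi(0)\qquad\text{on }\R^2 .
\end{equation}

\textbf{Step 4: Adding the solitons.} Let $\mathbf v=(\p_x^lv_j)_{1\le j\le M,\,0\le l\le N}$. By the Cauchy-Binet formula,
\[
\tau:=\Wr(A'\psi)=\sum_I\Delta_I(A')\,\Xi_I\,e^{\vt_I}.
\]
Here $\Xi_I$ is a polynomial in the $\p_x^lv_j$ with $l\le N-2$, which equals $V_I(\kappa+v)$ if the variables with $l\ge1$ vanish. By \eqref{vbound} we have $\Xi_I\approx1$. Thus $\tau>0$ everywhere, by Proposition \ref{prop:remove}(iv). By Lemma \ref{lem:darboux}(i),
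\[
u=q-2\p_x^2\log\tau,\qquad w=w_q-2\p_x\p_y\log\tau
\]
is a global classical solution. By \eqref{ident} and Proposition \ref{prop:remove}(i), $u(0)=Q(0)+g$.

Call $I$ a \emph{basis} if $\Delta_I(A')>0$. For bases $I$, let $p_I=\Delta_I(A')e^{\vt_I}/\sum_J\Delta_J(A')e^{\vt_J}$, so that $p=(p_I)$ lies in a simplex. The exchange property of bases gives the following fact.
\begin{equation}\label{dom}
\parbox{0.8\textwidth}{If the $\vt_j$ have a given order and are separated by at least $s$, then one basis $I$, which depends only on the order, satisfies $\vt_I\ge\vt_J+s$ for all other bases $J$.}
\end{equation}
On bounded time intervals, $\nabla_{x,y}\vt$ is bounded with all its derivatives, and hence so are $u$ and $w$. If $K$ is large, then on each of the cones $\pm x\ge K|y|$ the phases are separated by $c|x|-C$. By \eqref{dom}, $\log\tau-\vt_I-\log\Xi_I$ is constant there up to an error which decays exponentially with all its derivatives. Since $\nabla_{x,y}v_j\in H^\infty$, the solution is admissible.

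Let $\phi_I=\vt_I+\log\Xi_I$ and $\pi_I=p_I\Xi_I/\sum_Jp_J\Xi_J$. Then
\[
\p_x^2\log\tau=\sum_I\pi_I\p_x^2\phi_I+\frac12\sum_{I,J}\pi_I\pi_J(\p_x\phi_I-\p_x\phi_J)^2 .
\]
The right hand side is a smooth function of $p$ in the closed simplex and of $\mathbf v$ in a small ball. If the variables $\p_x^lv_j$ with $l\ge1$ are set to zero, it becomes $-\frac12\cQ_{A'}(\vt,\kappa+v)$. By Taylor's formula,
\begin{equation}\label{exp}
u-Q_\vt=q+\sum_{j=1}^M\sum_{l=1}^Nb_{jl}(p,\mathbf v)\,\p_x^lv_j
\end{equation}
with smooth bounded functions $b_{jl}$. Now (i) follows from \eqref{qbound} and \eqref{vbound}, and (ii) follows from \eqref{gam} and the decay in Proposition \ref{prop:jost}.

\textbf{Step 5: Scattering.} We consider $t\to+\infty$, the other case being the same. For $1\le l\le N$ and $k=\kappa_j$,
\[
\p_x^lv_j=-\p_x^l\cG_kq+\p_x\cG_k\p_x^{l-1}(v_j^2).
\]
The last term tends to zero in $L^2$, by the $L^4$ decay in Proposition \ref{prop:jost}. So $\p_x^lv_j(t)-S(t)\phi_{jl}\to0$ in $L^2$, where $\phi_{jl}=-\p_x^l\cG_kq_+\in L^2$. Also $\mathbf v\to0$ uniformly. By \eqref{exp}, it remains to show that $S(-t)\big[b_{jl}(p(t),0)S(t)\phi\big]$ converges in $L^2$ for each $\phi\in L^2$.

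Let $\mathcal O\subset\R^2$ be the set of $z$ for which the numbers $\theta_j(1,z)$ are distinct. Its complement is a finite union of lines, and $\det\nabla^2\omega=-36$. By density and linearity, we may assume that $\widehat\phi\in C_0^\infty(\{\xi\ne0\})$ and that $-\nabla\omega$ maps its support into the interior of a compact subset $\mathcal K$ of one component of $\mathcal O$. By non-stationary phase, the $L^2$ norm of $S(t)\phi$ outside $t\mathcal K$ tends to zero. By \eqref{gam}, $\gamma_{ij}/t\to0$ uniformly on $t\mathcal K$. So on $t\mathcal K$ the phases have a fixed order and are separated by $ct$, and by \eqref{dom} the vector $p$ converges uniformly to a vertex $p^*$ of the simplex. The limit therefore exists and equals $b_{jl}(p^*,0)\phi$. This proves (iii). \qed

\subsection{Proof of Corollary \ref{cor}}
By \eqref{V2}, the hypothesis \eqref{hyp} holds with $B=1$ if $g$ is small in $H^{m,0}$. Given $t$ and $z$, take $s=\vt(t,z)-\theta(t,z)$. The function $\cQ_{A'}(\vt,k)$ depends only on $k$ and the differences of the phases, and it is uniformly Lipschitz for $k$ near $\kappa$. The claim follows from Theorem \ref{thm:main}(ii). \qed

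\section{Further Notation and Preliminary Results}\label{sec:prelim}

We turn to the proof of Theorem \ref{thm:bil}. Write
\[
[u]_\iota=\|P_\iota u\|_{L^4}^\delta\|P_\iota u\|_\cV^{1-\delta}\ls\|P_\iota u\|_\cV,\qquad[u]=\|u\|_{D^0}^\delta\|u\|_{Z^0}^{1-\delta}.
\]
For every interval $\iota$ we have $[u_\lambda]_\iota\ls\lambda^{1/2}\min\{1,|\iota|/\lambda\}^\delta[u]$. H\"older's inequality and \eqref{sq} give two square sum bounds. For any $L$ intervals $\iota_i$ with bounded overlap,
\begin{equation}\label{sum1}
\sum_i[u_\lambda]_{\iota_i}^2\ls L^\delta\lambda\,[u]^2 .
\end{equation}
For $L$ consecutive intervals of length $\rho$,
\begin{equation}\label{sum2}
\sum_i[u_\lambda]_{\iota_i}^2\ls\Big(L\lambda\big(\tfrac\rho\lambda\big)^{2\delta}\|u\|_{D^0}^2\Big)^\delta\Big(\lambda\big(\tfrac{L\rho}\lambda\big)^{2\delta}\|u\|_{Z^0}^2\Big)^{1-\delta}\le L^{3\delta}\lambda\big(\tfrac\rho\lambda\big)^{2\delta}[u]^2 .
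\end{equation}
If $(\xi,\eta)=(\xi_1+\xi_2,\eta_1+\eta_2)$ and $s=\eta_1/\xi_1-\eta_2/\xi_2$, then we have the resonance identity
\begin{equation}\label{res}
\omega(\xi,\eta)-\omega(\xi_1,\eta_1)-\omega(\xi_2,\eta_2)=3\xi\xi_1\xi_2\Big(1+\frac{s^2}{\xi^2}\Big).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\iota,\iota'$ be intervals, one of which has length at most $\sigma$. Suppose that $\big||\xi|-|\xi'|\big|\ge r$ for all $\xi\in\iota$ and $\xi'\in\iota'$. Then
\[
\|P_\iota u\,P_{\iota'}v\|_{L^2}\ls\min\{1,\sigma/r\}^{1/6}\,[u]_\iota[v]_{\iota'} .
\]
\end{lemma}
\begin{proof}
For $r\le\sigma$ use H\"older's inequality and \eqref{V2}. Let $r>\sigma$, and consider free waves first. Splitting the intervals and taking complex conjugates, we may assume $\xi_1,\xi_2>0$. By Cauchy-Schwarz, the square of the best constant is at most a multiple of the supremum over $(\tau,\xi,\eta)$ of
\[
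\int\delta_0\big(\tau-\omega(\xi_1,\eta_1)-\omega(\xi-\xi_1,\eta-\eta_1)\big)\,d\xi_1d\eta_1\ls\int\frac{d\xi_1}{|s|},
\]
where $\delta_0$ is the Dirac mass and the last integral is taken along its support. Let $z=\xi_1-\xi_2$. By \eqref{res}, there is a real constant $a=a(\tau,\xi,\eta)$ such that along this support
\[
s^2=\frac{\xi^2}{4\xi_1\xi_2}(z^2-a)\ge z^2-a\ge0 .
\]
The variable $z$ lies in an interval of length $2\sigma$, and $|z|\ge r$. If $a\le0$, the integral is $O(\sigma/r)$. If $a>0$, then $z^2-a\ge r(|z|-\sqrt a)$ and the integral is $O((\sigma/r)^{1/2})$.

So the estimate for free waves holds with constant $C(\sigma/r)^{1/4}$. We transfer it to $U^2$ and interpolate with the $L^4$ estimate, exactly as in the proof of \cite[Corollary 2.21]{HHK}. This loses a power of $1+\log(r/\sigma)$ and gives
\[
\|P_\iota u\,P_{\iota'}v\|_{L^2}\ls(\sigma/r)^{1/5}\|P_\iota u\|_{V^2}\|P_{\iota'}v\|_{V^2}.
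\]
Take the geometric mean of this bound and $\|P_\iota u\|_{L^4}\|P_{\iota'}v\|_{L^4}$, with weights $1-\delta$ and $\delta$.
\end{proof}

In the next lemma, the weight in the controlling norm is converted into a gain for an arbitrary second factor.

\begin{lemma}\label{lem:gain}
For every interval $\iota$,
\[
\|u_\lambda\,P_\iota v\|_{L^2}+\|P_\iota(u_\lambda v)\|_{L^2}\ls\lambda^{1/2}\big(|\iota|/\lambda\big)^\delta\,[u]\,\|v\|_\cV .
\]
\end{lemma}
\begin{proof}
Let $\rho=|\iota|$. For the first term, decompose $u_\lambda$ dyadically according to the distance $r$ of $\xi$ from $\iota\cup(-\iota)$, collecting all distances below $\rho$ in one piece. Each piece has frequency in $O(1)$ intervals of length $O(r)$. By Lemma \ref{lem:basic}, the first term is at most
\[
C\sum_{r\gtrsim\rho}(\rho/r)^{1/6}\lambda^{1/2}(r/\lambda)^\delta\,[u]\,\|v\|_\cV,
\]
which is acceptable.

For the second term we may assume that $u$ has positive frequency. Let $\iota_i=[i\rho,(i+1)\rho)$, $u^i=P_{\iota_i}u_\lambda$ and $v^i=P_{\iota-\iota_i}v$. Then $P_\iota(u_\lambda v)=P_\iota\sum_iu^iv^i$. Expanding the square and applying Lemma \ref{lem:basic} to $u^iu^{i'}$, we find
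\[
\Big\|\sum_iu^iv^i\Big\|_{L^2}^2\le\sum_{i,i'}\|u^iu^{i'}\|_{L^2}\|v^i\|_{L^4}\|v^{i'}\|_{L^4}\ls\sum_{i,i'}\lr{i-i'}^{-1/6}a_ia_{i'},
\]
where $a_i=[u_\lambda]_{\iota_i}\|v^i\|_\cV$. The pairs with $\lr{i-i'}\approx L$ are covered by boundedly overlapping blocks of $O(L)$ consecutive indices. By Cauchy-Schwarz on each block, \eqref{sum2} and \eqref{sq}, they contribute at most
\[
CL^{3\delta-1/6}\lambda(\rho/\lambda)^{2\delta}[u]^2\|v\|_\cV^2 .
\]
Since $3\delta<\frac16$, this can be summed over dyadic $L\ge1$.
\end{proof}

\section{Multilinear Estimates}\label{sec:multi}

\subsection{The trilinear estimate}
We write $\|u\|_*=\|u\|_{0,*}$ for the quantity defined in Theorem \ref{thm:bil}, with $n=0$.

\begin{theorem}\label{thm:tri}
Let $\iota\subset\{\nu\le|\xi|\le2\nu\}$ be an interval of length $\sigma$. Let $\varphi=P_\iota\varphi$ have bounded support in time, with $\|\varphi\|_\cV\le\nu^{1/2}$. Then
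\[
\sum_{\lambda_1\le\lambda_2}\Big|\int u_{\lambda_1}v_{\lambda_2}\varphi\,dt\,dx\,dy\Big|\ls(\sigma/\nu)^\delta\|u\|_*\|v\|_* .
\]
\end{theorem}
\begin{proof}
Normalise $\|u\|_*=\|v\|_*=1$. Only terms with $\nu\ls\lambda_2$ can be non-zero. Let $d=c\lambda_1\lambda_2\nu$ with $c$ small. By \eqref{res}, the integral vanishes if $C_{<d}$ is applied to all three factors. So it is bounded by $I_u+I_v+I_\varphi$, where the subscript indicates a factor carrying $C_{\ge d}$, and each of the other two factors carries $C_{<d}$ or no cutoff.

A free wave satisfies $C_{\ge d}u=0$ and $C_{<d}u=u$. Hence, by \eqref{V2}, whether or not $u$ is free,
\[
\|C_{\ge d}u_{\lambda_1}\|_{L^2}\ls d^{-1/2}\lambda_1^{1/2},\qquad[u]+[C_{<d}u]\ls1 .
\]
The same holds for $v$, and $\|C_{\ge d}\varphi\|_{L^2}\ls d^{-1/2}\nu^{1/2}$. We may therefore omit the cutoffs $C_{<d}$ from the notation. Placing the factor with $C_{\ge d}$ in $L^2$ gives
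\[
I_u\ls\frac{\|(v_{\lambda_2}\varphi)_{\lambda_1}\|_{L^2}}{(\lambda_2\nu)^{1/2}},\qquad
I_v\ls\frac{\|u_{\lambda_1}\varphi\|_{L^2}}{(\lambda_1\nu)^{1/2}},\qquad
I_\varphi\ls\frac{\|P_{-\iota}(u_{\lambda_1}v_{\lambda_2})\|_{L^2}}{(\lambda_1\lambda_2)^{1/2}} .
\]

\textbf{Case 1: $\lambda_1\approx\lambda_2\gtrsim\nu$.} By Lemma \ref{lem:gain}, all three terms are $O((\sigma/\lambda_2)^\delta)$. The sum over $\lambda_2\gtrsim\nu$ is $O((\sigma/\nu)^\delta)$.

\textbf{Case 2: $\lambda_1\ll\lambda_2\approx\nu$.} Let $\rho=\min\{\sigma,\lambda_1\}$. Lemma \ref{lem:basic} gives $I_v\ls(\rho/\nu)^{1/6}$. For $I_\varphi$, split the frequency support of $u_{\lambda_1}$ into $O(\lambda_1/\rho)$ intervals $\iota_i$ of length at most $\rho$. The piece $P_{\iota_i}u_{\lambda_1}$ interacts only with $P_{-\iota-\iota_i}v_{\lambda_2}$, and the intervals $-\iota-\iota_i$ can be taken to have bounded overlap. By Lemma \ref{lem:basic}, Cauchy-Schwarz and \eqref{sum1},
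\[
I_\varphi\ls(\rho/\nu)^{1/6}(\lambda_1/\rho)^\delta\ls(\rho/\nu)^{1/8}.
\]
Summing these two bounds over $\lambda_1\ll\nu$ gives $O\big((\sigma/\nu)^{1/8}(1+\log(\nu/\sigma))\big)$, which is acceptable.

It remains to treat $I_u$. If $\lambda_1\le4\sigma$, the second bound in Lemma \ref{lem:gain} gives $I_u\ls(\lambda_1/\nu)^\delta$. If $\lambda_1>4\sigma$, only the frequencies of $v$ at distance between $\lambda_1/2$ and $2\lambda_1$ from $-\iota$ contribute. They form two intervals of length $O(\lambda_1)$, so Lemma \ref{lem:basic} gives
\[
I_u\ls(\sigma/\lambda_1)^{1/6}(\lambda_1/\nu)^\delta .
\]
In both ranges the sum over $\lambda_1$ is $O((\sigma/\nu)^\delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bil}}
Since $n\ge1$, we have $u,v\in L^4$, so $P_\iota\cI(u,v)$ is a well defined continuous $L^2$ valued function for every bounded interval $\iota$. Let $\iota\subset\{\nu\le|\xi|<2\nu\}$. On functions with frequency in $-\iota$, the operator $\p_x$ has norm $O(\nu)$ in $\cV$. By Lemma \ref{lem:dual},
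\[
\|P_\iota\cI(u,v)\|_\cV\ls\nu^{1/2}\sup_\varphi\sum_{\lambda_1,\lambda_2}\Big|\int u_{\lambda_1}v_{\lambda_2}\varphi\,dt\,dx\,dy\Big|,
\]
where $\varphi$ is as in Theorem \ref{thm:tri} for the interval $-\iota$. By symmetry we may assume $\lambda_1\le\lambda_2$, and then $\lr\nu^n\ls\lr{\lambda_2}^n$ in every non-zero term. Applying Theorem \ref{thm:tri} to $u$ and $\sum_\lambda\lr\lambda^nv_\lambda$, we obtain
\[
\lr\nu^n\|P_\iota\cI(u,v)\|_\cV\ls\nu^{1/2}(|\iota|/\nu)^\delta\|u\|_{n,*}\|v\|_{n,*},
\]
which is the claim. \qed

\begin{thebibliography}{99}
\bibitem{ARW} F. Ardila, F. Rinc\'on and L. Williams, \emph{Positroids and non-crossing partitions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 337--363.
\bibitem{Bo} J. Bourgain, \emph{On the Cauchy problem for the Kadomtsev-Petviashvili equation}, Geom. Funct. Anal. \textbf{3} (1993), 315--341.
\bibitem{CH} T. Candy and S. Herr, \emph{Conditional large data scattering results for the Dirac-Klein-Gordon system}, arXiv preprint, 2017.
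\bibitem{CK} S. Chakravarty and Y. Kodama, \emph{Classification of the line-soliton solutions of KPII}, J. Phys. A \textbf{41} (2008), 275209.
\bibitem{Chen} X. Chen, \emph{Scattering for the KP-II equation}, arXiv:2610.13753.
\bibitem{GY} K. Goodearl and M. Yakimov, \emph{Poisson structures on affine spaces and flag varieties. II}, Trans. Amer. Math. Soc. \textbf{361} (2009), 5753--5780.
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941; erratum, \textbf{27} (2010), 971--972.
\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\mathbb T^3)$}, Duke Math. J. \textbf{159} (2011), 329--349.
\bibitem{KP} B. B. Kadomtsev and V. I. Petviashvili, \emph{On the stability of solitary waves in weakly dispersing media}, Sov. Phys. Dokl. \textbf{15} (1970), 539--541.
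\bibitem{KT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.
\bibitem{KW} Y. Kodama and L. Williams, \emph{KP solitons and total positivity for the Grassmannian}, Invent. Math. \textbf{198} (2014), 637--699.
\bibitem{MS} V. B. Matveev and M. A. Salle, \emph{Darboux transformations and solitons}, Springer, 1991.
\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003), 735--753.
\bibitem{M1} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$}, Mem. Amer. Math. Soc. \textbf{238} (2015).
\bibitem{M2} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$. II}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{148} (2018), 149--198.
\bibitem{M3} T. Mizumachi, \emph{The phase shift of line solitons for the KP-II equation}, Fields Inst. Commun. \textbf{83}, Springer, 2019.
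\bibitem{M4} T. Mizumachi, \emph{Linear stability of elastic $2$-line solitons for the KP-II equation}, Quart. Appl. Math. \textbf{82} (2024).
\bibitem{MT} T. Mizumachi and N. Tzvetkov, \emph{Stability of the line soliton of the KP-II equation under periodic transverse perturbations}, Math. Ann. \textbf{352} (2012), 659--690.
\bibitem{Oh} S. Oh, \emph{Positroids and Schubert matroids}, J. Combin. Theory Ser. A \textbf{118} (2011), 2426--2435.
\bibitem{ON} R. O'Neil, \emph{Convolution operators and $L(p,q)$ spaces}, Duke Math. J. \textbf{30} (1963), 129--142.
\bibitem{Po} L. Pompili, \emph{On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$}, arXiv:2412.12530.
\bibitem{Sa} J.-C. Saut, \emph{Remarks on the generalized Kadomtsev-Petviashvili equations}, Indiana Univ. Math. J. \textbf{42} (1993), 1011--1026.
\bibitem{Wu} D. Wu, \emph{Stability of Kadomtsev-Petviashvili multi-line solitons}, arXiv preprint, 2022.
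\end{thebibliography}

\end{document}
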